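# Timescale for thermalization in the isolated Sachdev–Ye–Kitaev model: a rigorous derivation for every initial state

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Sachdev–Ye–Kitaev model of $N$ Majorana fermions, with any fixed even interaction order $q\ge4$, we prove that unitary evolution brings every initial state to macroscopic equilibrium within a time independent of $N$. The state may have any energy and may depend on the random couplings. Equilibrium holds for all extensive one-body observables in all single-particle bases at once, which is impossible for free fermions. It also holds for all few-body subsystems that avoid a small fraction of the fermions. The scaling with $N$ is optimal. The main step is a proof that the retarded Schwinger–Dyson equation holds in operator norm.

## 1. Introduction

In 1929 von Neumann proposed that unitary evolution by itself takes an isolated macroscopic system to equilibrium, whatever its initial state [1]. General theorems of this kind are now known, under assumptions on the spectrum and the eigenstates [2].

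Much less is known about *how long* this takes. General finite-time bounds involve many-body level spacings and are typically exponential in the system size [3]. Short times are known for a randomly chosen nonequilibrium subspace [4], but such a subspace does not describe few-body observables. For free lattice fermions, Tasaki proved that the coarse-grained density equilibrates from every initial state [5], and Hara and Koike obtained the optimal timescale [6]. A free system, however, conserves all its mode occupations.

The standard test case for rapid thermalization at strong interaction is the Sachdev–Ye–Kitaev (SYK) model [7]. It is expected to relax in a time independent of its size. The question is whether this holds for *every* state. A state adapted to the couplings might retain macroscopic order for a very long time, as metastable states of mean-field spin glasses do.

In this Letter we answer this question for one-body observables and few-body subsystems. Over any time interval whose length diverges with $N$, however slowly, the fraction of time spent out of equilibrium tends to zero, uniformly over all initial states. We make no assumption on the spectrum and no expansion in $1/q$ or in the inverse temperature.

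### 1.1. Comparison with works on the SYK model

Kourkoulou and Maldacena found that fermion bilinears decay in a particular family of pure states [8]. Other quenches have been studied through large-$N$ path integrals and at large $q$ [9], as has the growth of fermionic non-Gaussianity [10]. Eigenstate thermalization has been tested numerically [11]. These works concern particular states or small systems, and they do not give proofs of the large-$N$ limit.

Rigorous results cover the equality of quenched and annealed free energies [12], the limiting free energy and spectral edge [13], eigenvector delocalization [14], and operator growth at infinite temperature [15]. Fast mixing from every state is known for a *dissipative* dynamics at high temperature [16]. Recent finite-time criteria for isolated systems [17] take dynamical information, such as correlation functions, as an input. To our knowledge, none of these results gives a size-independent equilibration time for arbitrary states of the isolated model.

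We use several known techniques. The reduction of an every-state statement to the operator norm of a time-averaged squared deviation is as in [6]. Discarding fermionic signs in Gaussian moments appears in [18]. Norm bounds for Majorana polynomials, and the strong concentration they imply, appear in [12,19]. The differential inequality in Appendix C follows the method of [20].

## 2. The setup and the main result

### 2.1. The SYK model

Let $N$ be even. Let $\gamma_1,\dots,\gamma_N$ be Hermitian operators on $\mathcal H=\mathbb C^{2^{N/2}}$ with $\{\gamma_j,\gamma_l\}=2\delta_{jl}$. For $u\in\mathbb R^N$ put $\gamma(u)=\sum_ju_j\gamma_j$. For $S=\{j_1<\dots<j_k\}$ put
$$\gamma_S=i^{k(k-1)/2}\gamma_{j_1}\cdots\gamma_{j_k},$$
which is Hermitian and unitary.

Fix an even $q\ge4$. The Hamiltonian is
$$H=\sigma\sum_{|I|=q}g_I\gamma_I,\qquad \sigma^2=\frac{(q-1)!}{4N^{q-1}},\tag{1}$$
where the $g_I$ are independent standard Gaussians. The constant in $\sigma$ only fixes the unit of time.

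We write $X(t)=e^{iHt}Xe^{-iHt}$, $\Psi(t)=e^{-iHt}\Psi(0)$, and $[\,\cdots]_\tau=\tau^{-1}\int_0^\tau(\cdots)\,dt$. States are normalized. Constants $C,c>0$ never depend on $N$.

### 2.2. Macroscopic equilibrium

Let $\mathcal A$ be the set of real antisymmetric $N\times N$ matrices with operator norm at most $1$. Our macroscopic observables are
$$M_A=\frac iN\sum_{j,l}A_{jl}\gamma_j\gamma_l,\qquad A\in\mathcal A.\tag{2}$$
For example, any orthonormal basis of $\mathbb R^N$, grouped in pairs, defines $N/2$ fermionic modes with occupation numbers $n_a$. For any set $B$ of these modes, the density deviation $\frac4N\sum_{a\in B}(n_a-\frac12)$ has the form (2). We put
$$\Delta(\Psi)=\sup_{A\in\mathcal A}\langle\Psi|M_A^2|\Psi\rangle .$$

For few-body observables we put
$$d_k(\Psi)=\frac1N\max\sum_i\bigl|\langle\Psi|\gamma_{S_i}|\Psi\rangle\bigr|,$$
where the maximum is over all families of disjoint $k$-element sets $S_i$.

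To interpret $d_k$, suppose that $d_1,\dots,d_k\le\eta^2$. For each $r\le k$, delete a maximal disjoint family of $r$-element sets with $|\langle\gamma_S\rangle|>\eta$. At most $k^2\eta N$ fermions are deleted. *Every* nonconstant monomial of degree at most $k$ in the remaining fermions then has expectation at most $\eta$ in modulus.

Fix $\varepsilon>0$ and $k\ge1$. Let $P^A_{\rm neq}$ be the spectral projection of $M_A$ onto $\{|x|>\varepsilon\}$. We say that $\Psi$ is *in equilibrium* if $\langle\Psi|P^A_{\rm neq}|\Psi\rangle\le\varepsilon$ for all $A\in\mathcal A$, and $d_r(\Psi)\le\varepsilon$ for all $r\le k$.

### 2.3. Main result

**Theorem 1.** *The SYK model equilibrates on a timescale of order one. More precisely, let $\tau_N\to\infty$ be any sequence. Then, in probability as $N\to\infty$,*
$$\sup_{\Psi(0)}\ \frac1{\tau_N}\Bigl|\{t\in[0,\tau_N]:\Psi(t)\text{ is not in equilibrium}\}\Bigr|\longrightarrow0 .$$

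The scaling is optimal. If $A\in\mathcal A$ is orthogonal, then $M_A$ has an eigenvector with eigenvalue $1$. Lemma 3 below gives $\|\frac d{dt}M_A(t)\|\le C$. For small $\varepsilon$, this state therefore needs a time bounded away from zero to equilibrate.

Theorem 1 follows from a quantitative statement. Let
$$\delta=\delta(\tau)=\sqrt{q/\log\tau}.$$

**Theorem 1′.** *Fix $\tau>1$ and $k\ge1$. With probability tending to one as $N\to\infty$, every initial state satisfies*
$$[\Delta(\Psi(t))]_\tau\le6\,\delta(\tau),\qquad [d_k(\Psi(t))]_\tau\le2\,\delta(\tau).\tag{3}$$

To deduce Theorem 1, cover $[0,\tau_N]$ by at most $2\tau_N/\tau$ intervals of length $\tau$. Since (3) holds for every initial state, it holds on each interval. Use $P^A_{\rm neq}\le M_A^2/\varepsilon^2$ and Markov's inequality in $t$. Then let $N\to\infty$, and afterwards $\tau\to\infty$.

**Remarks.**

(a) By convexity, (3) also holds for mixed states. Hence all stationary states are in equilibrium, with probability tending to one. This includes every eigenstate and the Gibbs state at every temperature. The values approached in Theorem 1 are therefore the thermal values.

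(b) The matrix $A$ may depend on the couplings, the state and the time. For a quadratic Hamiltonian, $\Delta(\Psi(t))$ is constant in time, so the theorem is false for $q=2$. The condition $q\ge4$ is essential in Lemma 3(c).

(c) The thermal values of our observables do not depend on the temperature. We do not prove thermalization of temperature-dependent quantities, such as the two-time Green's function. We also do not claim that the logarithmic dependence on $\tau$ is sharp.

## 3. The key estimate for the time average

Define the isometry $\Gamma(t):\mathcal H\to\mathbb C^N\otimes\mathcal H$ by
$$\Gamma(t)\Psi=N^{-1/2}\sum_je_j\otimes\gamma_j(t)\Psi .$$
An operator $X$ on $\mathcal H$ written to the left of $\Gamma$ means $1\otimes X$. We have $M_A(t)=i\,\Gamma(t)^\dagger(A\otimes1)\Gamma(t)$, and we define
$$G(t,t')=\Gamma(t)^\dagger\Gamma(t')=\frac1N\sum_j\gamma_j(t)\gamma_j(t').$$

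On the space of operators on $\mathcal H$, with the Hilbert–Schmidt norm $\|\cdot\|_2$, define the self-adjoint contraction
$$\Phi(t,t')X=\frac1N\sum_j\gamma_j(t)\,X\,\gamma_j(t').\tag{4}$$
If we regard $X$ as a state of two copies of the system, then $\Phi(t,0)$ measures the correlation between an evolving copy and a frozen one. Our key estimate says that no joint state can keep this correlation for long.

**Proposition 2.** *For every fixed $\tau>0$, the probability of the event*
$$\mathcal G=\Bigl\{g:\ \Bigl\|\int_0^\tau\Phi(t,0)^q\,dt\Bigr\|\le3\Bigr\}\tag{5}$$
*tends to one as $N\to\infty$.*

We derive Theorem 1′ from it by means of two lemmas, proved in Appendices B and C.

**Lemma 3** (Regularity in operator norm). *There are constants $C,t_0>0$ and a set $\mathcal R$ of couplings, of probability at least $1-e^{-N}$ for large $N$, with the following properties. Here $\tau$ is fixed, and $o(1)$ depends only on $N,q,\tau$.*

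*(a) If $g\in\mathcal R$, the entire function $\Gamma(z)$ satisfies $\|\Gamma(z)\|\le C$ for $|\mathrm{Im}\,z|\le t_0$.*

*(b) If $g\in\mathcal R$, $\|u\|\le1$ and $|t|\le\tau$, then $\|\{\Gamma(t),\gamma(u)\}\|\le o(1)$.*

*(c) If $g,g'\in\mathcal R$, $\|g-g'\|_2\le N^{5/4}$ and $|t|\le\tau$, then $\|\Gamma_g(t)-\Gamma_{g'}(t)\|\le o(1)$.*

By (a), each time derivative of $\Gamma$, $G$, $M_A$ and $\Phi$ is bounded uniformly in $N$. By (b) and time translation, $G(t,t')$ and $M_A(t)$ commute up to $o(1)$ with each $e^{iHs}\gamma(u)e^{-iHs}$. They are themselves averages of products of two such operators. Hence, for $g\in\mathcal R$ and times in $[0,\tau]$,
$$\text{all }G(t,t')\text{ and }M_A(s)\text{ commute with one another up to }o(1).\tag{6}$$

To use (6), we pass to the $C^*$-algebra $\mathfrak Q$ of bounded sequences of operators, indexed by $N$, modulo sequences tending to zero. Its norm is $\limsup_N\|\cdot\|$. In a commutative unital $C^*$-subalgebra, the norm of an element is the largest modulus of its value at a character.

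For the second lemma, let $P_j$ be the linear map that keeps the monomials $\gamma_S$ with $j\in S$ and annihilates the others. Call $O=\sum_{|S|=k}a_S\gamma_S$, with real $a_S$, *admissible of degree $k$* if
$$\max_a\|P_aO\|\le1,\qquad\sum_{a\ne b}\|P_aP_bO\|^2\le kN .$$
Both $\frac N2M_A$ and $\sum_i\pm\gamma_{S_i}$, with disjoint $k$-element sets $S_i$, are admissible.

For $R\in SO(N)$, let $O^R$ be obtained by substituting $\gamma(Re_j)$ for each $\gamma_j$. This map is a unitary conjugation.

**Lemma 4** (A randomly rotated observable). *Fix $\tau>1$ and $k$, and let $N\ge N_0(q,\tau,k)$. Let $g\in\mathcal G$, and let $t\mapsto O_t$ be a step function with admissible values of degree $k$. For Haar-distributed $R$,*
$$\mathbb E_R\,\lambda_{\max}\bigl([e^{iHt}O_t^Re^{-iHt}]_\tau\bigr)\le1.7\,N\delta/\sqrt k .\tag{7}$$

Rotating the observable is unitarily equivalent to rotating $H$ by $R^{-1}$. The latter acts orthogonally on $g$, so it preserves the law of $H$. It also preserves $\mathcal G$, because (4) does not depend on the choice of orthonormal basis.

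**Proof of Theorem 1′, based on Proposition 2.**

*Step 1: one observable.* For a step function $A:[0,\tau]\to\mathcal A$, let $\lambda_A(g)$ be the largest eigenvalue of $[M_{A(t)}(t)]_\tau$. This operator is traceless, so $\lambda_A\ge0$. Lemma 4 with $k=2$ and rotation invariance give
$$\mathbb E[1_{\mathcal G}\lambda_A]\le2.41\,\delta .$$
By Markov's inequality, the set $B_A=\{g\in\mathcal R:\lambda_A(g)\le5\delta\}$ has probability at least $1/3$ for large $N$, uniformly in $A$.

*Step 2: all observables.* A standard Gaussian vector in any dimension satisfies [21]
$$\mathbb P(B)\,\mathbb P(\operatorname{dist}(g,B)\ge u)\le e^{-u^2/4}.$$
Thus $g$ is within distance $N^{5/4}$ of $B_A$, except with probability $3e^{-N^{5/2}/4}$. If also $g\in\mathcal R$, Lemma 3(c) gives $\lambda_A(g)\le5\delta+o(1)$.

Consider step functions on $\lceil\log N\rceil$ equal cells, with values in a $1/N$-net of $\mathcal A$ in operator norm. The net can be chosen so that there are at most $\exp(CN^2\log^2N)$ of them, and a union bound covers them all. Replacing an arbitrary step function by its cell averages, and then by net points, changes $\lambda_A$ by $o(1)$. Therefore, with probability tending to one, $g\in\mathcal R$ and
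$$\lambda_A(g)\le5\delta+o(1)\quad\text{for all step functions }A:[0,\tau]\to\mathcal A.\tag{8}$$

*Step 3: the squared deviation.* Divide $[0,\tau]$ into a fixed number $m$ of equal cells. Given $\Psi(0)$, choose $A_a$ attaining $\Delta(\Psi(t))$ at the left end of cell $a$. Let $X_a$ be the average of $M_{A_a}(t)$ over that cell. Then
$$[\Delta(\Psi(t))]_\tau\le\Bigl\|\frac1m\sum_aX_a^2\Bigr\|+\frac{C\tau}m .$$

Take any sequence of couplings in $\mathcal R$ satisfying (8), and any sequence of initial states. By (6), the $X_a$ commute in $\mathfrak Q$. Let a character assign them the values $x_a\in[-1,1]$. Applying (8) to the step function with values $x_aA_a$ gives $m^{-1}\sum_ax_aX_a\le5\delta$ in $\mathfrak Q$. Evaluating the character gives $m^{-1}\sum_ax_a^2\le5\delta$.

The norm above is therefore at most $5\delta+o(1)$, uniformly. Choosing $m$ large proves the first bound in (3).

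*Step 4: few-body observables.* Fix $g\in\mathcal G$ with $\|\Gamma'(0)\|\le C$. This condition is rotation invariant, and its probability tends to one. Let $O_t$ be a step function on $\lceil N^{3/5}\rceil$ equal cells, with values $\sum_i\pm\gamma_{S_i}$ as above. There are at most $\exp(CN^{8/5}\log N)$ such functions.

The eigenvalue in (7) is $\sqrt N$-Lipschitz in $R$ for the Hilbert–Schmidt distance, because
$$\|O_t^R-O_t^{R'}\|\le\sum_j\|(R-R')e_j\| .$$
An $L$-Lipschitz function on $SO(N)$ exceeds its mean by $u$ with probability at most $e^{-cNu^2/L^2}$ [22]. Take $u=N^{9/10}$. With probability tending to one over $R$, all these eigenvalues are then at most $1.7N\delta+N^{9/10}$.

For unit $u$ we have $\|[H,\gamma(u)]\|\le\sqrt N\|\Gamma'(0)\|$. Hence $N^{-1}e^{iHt}O_t^Re^{-iHt}$ varies by $O(N^{-1/10})$ within a cell. Given $\Psi(0)$, choose the optimal family and signs at the left end of each cell. This gives $[d_k]_\tau\le1.7\delta+o(1)$ in the rotated basis, for every initial state. Rotation invariance of the law of $H$ proves the second bound in (3). ∎

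## 4. Proof of Proposition 2

We realize the couplings for all $N$ on one probability space. Almost surely, $g\in\mathcal R$ for all large $N$.

### 4.1. The Schwinger–Dyson equation in operator norm

Put
$$K(t,t')=\tfrac12\bigl(G(t,t')+G(t',t)\bigr),\qquad \Sigma(t,t')=\tfrac12\bigl(G(t,t')^{q-1}+G(t',t)^{q-1}\bigr).$$
Note that $K(t,t)=1$. The following lemma, proved in Appendix D, makes no reference to a state.

**Lemma 5.** *Almost surely, and uniformly for $0\le t'\le t\le\tau$,*
$$\Bigl\|\partial_tK(t,t')+\int_{t'}^t\Sigma(t,s)K(s,t')\,ds\Bigr\|\longrightarrow0 .\tag{9}$$

### 4.2. Reduction to scalar kernels

Let $G(t,t')$ act on the Hilbert–Schmidt space by left multiplication, and write $\Phi(t)=\Phi(t,0)$. By Lemma 3(b), $G(t,t')$ commutes with $\Phi(s)$ up to $o(1)$. Moreover,
$$[\Phi(t),\Phi(s)]X=\frac1{N^2}\sum_{j,l}\{\gamma_l(t),\gamma_j(s)\}\,X\,\gamma_j\gamma_l+O(\|X\|_2/N).$$
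By the Schwarz inequality in $l$, the first term has norm at most $\max_j\|\{\Gamma(t),\gamma_j(s)\}\|\,\|X\|_2$. This is $o(1)\|X\|_2$.

Thus the $G(t,t')$ and $\Phi(s)$ generate a commutative $C^*$-subalgebra of $\mathfrak Q$, now formed from operators on the Hilbert–Schmidt spaces. Fix a character. We keep the symbols $G,K,\Sigma$ for their values, and write $\varphi(t)\in\mathbb R$ for the value of $\Phi(t)$. The uniform derivative bounds allow us to interchange the character with time derivatives and integrals. It suffices to prove
$$\int_0^\tau\varphi(t)^q\,dt\le2 .\tag{10}$$

For complex numbers $c_a$, the Schwarz inequality gives
$$\Bigl\|\sum_ac_a\Phi(t_a)X\Bigr\|_2^2\le\frac1N\sum_j\Bigl\|\sum_ac_a\gamma_j(t_a)X\Bigr\|_2^2=\sum_{a,b}\bar c_ac_b\langle X,G(t_a,t_b)X\rangle .$$
Hence the scalar kernel $G(t,t')-\varphi(t)\varphi(t')$ is positive semidefinite. Pointwise products and real parts preserve this property. With $b=\varphi^{q-1}$, we obtain the kernel inequalities
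$$K\succeq\varphi\otimes\varphi,\qquad\Sigma\succeq b\otimes b .\tag{11}$$

### 4.3. Estimating $\int\varphi^q$

Define
$$w(t)=\int_0^tK(t,t')b(t')\,dt',\qquad Q=\int_0^\tau b(t)w(t)\,dt .$$
By (9),
$$w'(t)=b(t)-\int_0^t\Sigma(t,s)w(s)\,ds .$$
Multiply by $w(t)$ and integrate. The symmetry of $\Sigma$ and (11) give
$$Q=\frac{w(\tau)^2}2+\frac12\iint_{[0,\tau]^2}w(t)\Sigma(t,s)w(s)\,dt\,ds\ \ge\ \frac{Q^2}2 ,$$
so $Q\le2$. On the other hand, the symmetry of $K$ and (11) give
$$Q=\frac12\iint_{[0,\tau]^2}b(t)K(t,t')b(t')\,dt\,dt'\ \ge\ \frac12\Bigl(\int_0^\tau\varphi^q\,dt\Bigr)^2 .$$
This proves (10), and hence Proposition 2. ∎

## 5. Conclusion

We proved that the isolated SYK model, for each fixed even $q\ge4$, reaches macroscopic equilibrium from every initial state in a time independent of its size. No choice of state, energy or single-particle basis sustains macroscopic one-body order. The mechanism is visible in (11): a persistent correlation contributes to the self-energy, which then damps it. The SYK interaction couples all the fermions, and the corresponding problem for short-range interactions lies outside the present method.

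# END MATTER

## A. Comparison with commuting variables

Let $X=\sum_\alpha X_\alpha g^\alpha$ be a polynomial in $g$ with operator coefficients. Let $f=\sum_\alpha f_\alpha g^\alpha$ be a scalar polynomial. Write $X\prec f$ if $\|X_\alpha\|\le f_\alpha$ for every $\alpha$. This relation respects sums, products, adjoints and the derivatives $\partial_I=\partial/\partial g_I$. For block matrices it is meant entrywise.

**Lemma 6.** *Let $X\prec f$, where $X$ is a block matrix with $n$ block rows. For every integer $p\ge1$,*
$$\mathbb E\|X\|^{2p}\le n\,2^{N/2}\,\mathbb E\|f\|^{2p}.$$

*Proof.* Expand $\mathbb E\operatorname{Tr}(XX^\dagger)^p$ in monomials of $g$. Every Gaussian moment is nonnegative, and the trace of each product of coefficients is at most $2^{N/2}$ times the product of their norms. The result is at most $2^{N/2}\,\mathbb E\operatorname{Tr}(ff^T)^p$. ∎

Let $\gamma_j^{(n)}$ be the $n$-th derivative of $\gamma_j(t)$ at $t=0$. We have
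$$i[H,\gamma_j]=2\sigma\sum_{I\ni j}g_Ib_{Ij},\qquad b_{Ij}=i\gamma_I\gamma_j .\tag{12}$$
The operator $b_{Ij}$ is Hermitian, and equals $\prod_{l\in I\setminus j}\gamma_l$ up to a phase.

Compare (12) with the ordinary differential equation on $\mathbb C^N$
$$\dot x_j=2\sigma\sum_{I\ni j}g_I\prod_{l\in I\setminus j}x_l .\tag{13}$$
Let $x^{(n)}$ be the $n$-th time derivative of its solution at $t=0$, viewed as a polynomial in the initial point. With $\mathbf 1=(1,\dots,1)$, put
$$v^{(n)}=x^{(n)}(\mathbf 1),\qquad D^{(n,r)}_{l,S}=\Bigl(\prod_{j\in S}\frac{\partial}{\partial x_j}\Bigr)x^{(n)}_l(\mathbf 1),\qquad |S|=r,\quad 1\le r\le q .$$

Apply the Leibniz rule repeatedly to (12) and (13), without simplifying products. The terms correspond one to one. Each monomial in $x$ corresponds to a word of odd length in the same letters $\gamma_l$, multiplied by a phase.

Let $P_S=\prod_{j\in S}P_j$. This map either keeps a word or annihilates it, and it annihilates the word unless every letter of $S$ occurs. Also, two odd words with no common letter anticommute. Therefore
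$$\gamma_l^{(n)}\prec v^{(n)}_l,\qquad P_S\gamma_l^{(n)}\prec D^{(n,r)}_{l,S},\qquad\{\gamma_j^{(n)},\gamma_l^{(n')}\}\prec2\bigl(D^{(n,1)}D^{(n',1)T}\bigr)_{jl}.\tag{14}$$

Define
$$\zeta(g)=\frac{2\sigma N^{(q-2)/2}}{(q-1)!}\max\Bigl|\sum_{j_1,\dots,j_q\text{ distinct}}g_{\{j_1,\dots,j_q\}}\,y^1_{j_1}\cdots y^q_{j_q}\Bigr|,\qquad Z=1+\zeta(g),$$
where the maximum is over complex unit vectors $y^1,\dots,y^q$. Write $|x|=N^{-1/2}\|x\|_2$.

**Lemma 7.** *We have $\zeta(g)\le CN^{-1/2}\|g\|_2$ and $\|Z\|_{L^p}\le C(1+\sqrt{p/N})$. For all complex $g$ and all $n\ge0$,*
$$|v^{(n)}|+\|D^{(n,r)}\|\le C\,n!\,(CZ)^n .\tag{15}$$

*Proof.* For fixed $y^1,\dots,y^q$, the expression defining $\zeta$ is the modulus of a linear functional of $g$ with norm at most $CN^{-1/2}$. This gives the first bound.

Restrict each $y^a$ to a $1/(2q)$-net of the unit sphere. This loses at most a factor $2$ and leaves $e^{CN}$ Gaussian variables of variance at most $C/N$. The moment bound follows.

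The vector field in (13) satisfies $|\dot x|\le Z|x|^{q-1}$. For complex initial data with $|x|\le2$, the solution is therefore analytic and satisfies $|x(t)|\le3$ for $|t|\le3^{1-q}/Z$. Cauchy's estimate gives $|x^{(n)}|\le3\,n!\,(3^{q-1}Z)^n$ on this ball. Since $|\mathbf 1|=1$, this bounds $v^{(n)}$.

Now apply Cauchy's estimate in the initial point, noting that $|e_j|=N^{-1/2}$. For fixed $j_2,\dots,j_r$, the matrix
$$\bigl(\partial_{x_{j_1}}\cdots\partial_{x_{j_r}}x_l^{(n)}(\mathbf 1)\bigr)_{l,j_1}$$
has norm at most $C\,n!\,(CZ)^nN^{-(r-1)/2}$. Place these $N^{r-1}$ matrices side by side. The result has norm at most $C\,n!\,(CZ)^n$ and contains $D^{(n,r)}$ as a submatrix. ∎

## B. Proof of Lemma 3

*The set $\mathcal R$ and part (a).* Let $B_0(z)=\Gamma(z)$. For $1\le r\le q$, let $B_r(z)$ be the block matrix $(P_S\gamma_l(z))_{l,\,|S|=r}$.

For $1\le n\le N$ choose $p=\lceil N/n\rceil$, so that $N\le np\le2N$. Lemmas 6 and 7 and (14) give
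$$\mathbb E\|B_r^{(n)}(0)\|^{2p}\le N2^{N/2}(C^nn!)^{2p}.$$
Let $\mathcal R$ be the set on which $\|B_r^{(n)}(0)\|\le(eC)^nn!$ for all $0\le r\le q$ and $1\le n\le N$. Its complement has probability at most $(q+1)N^22^{N/2}e^{-2N}$, which is below $e^{-N}$ for large $N$.

Since $\sum_j\gamma_j[H,\gamma_j]=-2qH$, we have $\|H\|\le N\|\Gamma'(0)\|\le CN$ on $\mathcal R$. Each $P_j$ is a contraction, because $1-2P_j$ is the automorphism that changes the sign of $\gamma_j$. For $n>N$ it follows that
$$\|B_r^{(n)}(0)\|\le N^q(2\|H\|)^n\le C^nn! .$$
Also $\|B_r(0)\|\le1$. Summing the Taylor series gives, for some $t_0>0$,
$$\|B_r(z)\|\le C\qquad(|z|\le t_0,\ 0\le r\le q).\tag{16}$$
Since $\Gamma(t+z)=e^{iHt}\Gamma(z)e^{-iHt}$ for real $t$, part (a) follows.

*A continuation principle.* Consider operator-valued analytic functions $F_N$ on the strip $|\mathrm{Im}\,z|<t_0$, locally bounded uniformly in $N$. Suppose that they tend to zero in norm on a real interval, or that each Taylor coefficient at $0$ does. Then they tend to zero in norm, locally uniformly in the strip.

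Indeed, Montel's theorem and the identity theorem apply to $\langle\xi_N,F_N(z)\eta_N\rangle$ for arbitrary unit vectors $\xi_N,\eta_N$. Since any additional parameters may also vary with $N$, the conclusion is uniform in them. By (a), it is therefore enough to prove (b) and (c) for $|t|\le t_0$.

*Part (b).* For odd $X$ we have $\{X,\gamma_j\}=2(P_jX)\gamma_j$. The column $(u_j\gamma_j)_j$ has norm $\|u\|$. Hence
$$\|\{\Gamma(t),\gamma(u)\}\|\le2N^{-1/2}\|B_1(t)\|\le CN^{-1/2}.$$

*Part (c).* Let $\nu_m$ be the least constant such that
$$\Bigl\|\sum_{|I|=m}h_I\gamma_I\Bigr\|^2\le\nu_m\|h\|_2^2$$
for all real $h$. Then $\nu_0=\nu_1=1$. Grouping terms by their smallest index and using the Schwarz inequality gives $\nu_m\le N\nu_{m-1}$.

For $m=3$ there is a better bound. Distinct cubic monomials commute if they share exactly one index, and anticommute otherwise. Thus $X=\sum_{|I|=3}h_I\gamma_I$ satisfies
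$$X^2+2\|h\|_2^2=\sum_j(P_jX)^2 .$$
Since $\|P_jX\|^2\le\nu_2\sum_{I\ni j}h_I^2$, we get $\nu_3\le3N$. Because $q\ge4$, it follows that
$$\nu_m\le3N^{q-3}\qquad(0\le m\le q-1).$$

Put $h=g'-g$ and $V=H_{g'}-H_g$. Up to a unitary factor, $P_SV$ is a real combination of monomials of degree $q-|S|$. Hence
$$\sum_{S\ne\emptyset}\|P_SV\|^2\le C\sigma^2N^{q-3}\|h\|_2^2\le CN^{-2}\|h\|_2^2 .$$

For even $|I|$ we have $\gamma_IX\gamma_I=\prod_{j\in I}(1-2P_j)X$. Expanding the product gives the exact identity
$$[V,X]=\sum_{S\ne\emptyset}(-2)^{|S|}(P_SX)(P_SV).$$
Apply it to each $X=\gamma_l(t)$, evolved with $H_g$, and use (16). For $|t|\le t_0$ we obtain
$$\|[V,\Gamma_g(t)]\|\le N^{-1/2}\sum_{r=1}^q2^r\|B_r(t)\|\Bigl(\sum_{|S|=r}\|P_SV\|^2\Bigr)^{1/2}\le CN^{-3/2}\|h\|_2\le CN^{-1/4}.$$
Duhamel's formula
$$\Gamma_{g'}(t)-\Gamma_g(t)=i\int_0^te^{iH_{g'}s}\,[V,\Gamma_g(t-s)]\,e^{-iH_{g'}s}\,ds$$
completes the proof. ∎

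## C. Proof of Lemma 4

Let $F(R)$ be the Hermitian operator in (7). For $a<b$, let $\nabla_{ab}$ be the left-invariant vector field on $SO(N)$ that generates rotations in the $(a,b)$ plane. It acts by
$$\nabla_{ab}O^R=\bigl(\tfrac12[\gamma_a\gamma_b,O]\bigr)^R,\qquad \tfrac12[\gamma_a\gamma_b,O]=\gamma_a\gamma_b(P_a+P_b-2P_aP_b)O .\tag{17}$$
Since $P_a+P_b-2P_aP_b=P_a+(1-2P_a)P_b$, admissibility gives $\|\nabla_{ab}F\|\le2$.

Moreover, $\nabla_{ab}^2\gamma_S^R$ equals $-\gamma_S^R$ if exactly one of $a,b$ lies in $S$, and is zero otherwise. Hence
$$-\sum_{a<b}\nabla_{ab}^2F=k(N-k)F .$$

For $\theta>0$ let $m(\theta)=\mathbb E_R\operatorname{Tr}e^{\theta F}$ and $\rho=e^{\theta F}/\operatorname{Tr}e^{\theta F}$. Integration by parts on $SO(N)$ and Duhamel's formula give
$$k(N-k)\,m'(\theta)=\theta\,\mathbb E_R\Bigl[\operatorname{Tr}e^{\theta F}\int_0^1h(s)\,ds\Bigr],\tag{18}$$
where
$$h(s)=\sum_{a<b}\operatorname{Tr}\bigl(\rho^s\,\nabla_{ab}F\,\rho^{1-s}\,\nabla_{ab}F\bigr).$$
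In an eigenbasis of $\rho$, the function $h$ is a nonnegative combination of exponentials. It is therefore log-convex. It also satisfies $h(s)=h(1-s)$ and $h(0)\le2N^2$.

We now bound $h(1/2)$. Introduce the Hilbert norm $\|Y\|_\rho=\|\rho^{1/4}Y\rho^{1/4}\|_2$, which is at most $\|Y\|$. Then $h(1/2)=\sum_{a<b}\|\nabla_{ab}F\|_\rho^2$. By (17),
$$\nabla_{ab}F=Y_{ab}-Y_{ba}-2E_{ab},\qquad Y_{ab}=[\gamma_a^R(t)Q_b(t)]_\tau .$$
Here $Q_b(t)$ is the operator $\gamma_bP_bO_t$, rotated and evolved, so $\|Q_b(t)\|\le1$. The term $E_{ab}$ is the time average of $\gamma_a\gamma_bP_aP_bO_t$, rotated and evolved. Thus $\sum_{a\ne b}\|E_{ab}\|^2\le kN$.

Summing over $a$ produces the operator (4):
$$\sum_{a,b}\|Y_{ab}\|_\rho^2=\frac N{\tau^2}\iint\sum_b\bigl\langle\rho^{1/2},\,\Phi(t,t')\bigl(Q_b(t)\rho^{1/2}Q_b(t')^\dagger\bigr)\bigr\rangle\,dt\,dt'\le\frac{N^2}{\tau^2}\iint\|\Phi(t,t')\rho^{1/2}\|_2\,dt\,dt' .$$
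For fixed $t'$, right multiplication by $e^{iHt'}$ conjugates $\Phi(t,t')$ to $\Phi(t,0)$ for all $t$ simultaneously. Since $\|\rho^{1/2}\|_2=1$, Jensen's inequality and (5) bound the last expression by $N^2(3/\tau)^{1/q}$.

For large $N$ we obtain, using $2\cdot3^{1/q}<3$,
$$h(1/2)\le\Bigl(\sqrt2\,N(3/\tau)^{1/(2q)}+\sqrt{2kN}\Bigr)^2\le3N^2\tau^{-1/q}.$$
Log-convexity gives $h(s)\le3N^2\tau^{-2s/q}$ on $[0,\frac12]$, and hence $\int_0^1h(s)\,ds\le3N^2\delta^2$.

For $N\ge4k$, integrating (18) now gives
$$\log m(\theta)\le\frac N2\log2+\frac{2\theta^2N\delta^2}k .$$
Finally, $\mathbb E_R\lambda_{\max}(F)\le\theta^{-1}\log m(\theta)$. Optimizing over $\theta$ yields $2\sqrt{\log2}\,N\delta/\sqrt k$, which is less than $1.7N\delta/\sqrt k$. ∎

## D. Proof of Lemma 5

By unitary conjugation we may take $t'=0$. On $\mathcal R$, the function
$$\mathcal E(t)=\partial_tK(t,0)+\int_0^t\Sigma(t,s)K(s,0)\,ds$$
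is analytic in the strip of Lemma 3(a), and locally bounded there uniformly in $N$. By the continuation principle, it suffices to show that each of its Taylor coefficients at $0$ tends to zero almost surely.

In this appendix, constants may depend on the order of the coefficient. We write $X=\mathcal O(a_N)$ if, for each fixed integer $\ell\ge1$, the $L^{\ell N}$ norm of $\|X\|$ is at most $C_\ell a_N$. By Lemmas 6 and 7,
$$X\prec f\ \text{ and }\ |f|\le Ca_NZ^c\quad\Longrightarrow\quad X=\mathcal O(a_N).\tag{19}$$

*Step 1: reordering.* A *paired average* is an average over $j_1,\dots,j_r\in\{1,\dots,N\}$ of a product of $2r$ factors $\gamma^{(n)}_{j_a}$, in which each summation symbol occurs exactly twice. By (14), it is dominated by a product of $r$ polynomials of the form $N^{-1}v^{(n)}\cdot v^{(n')}$.

Exchange two adjacent factors with different summation symbols, and change the sign. The error contains their anticommutator. By (14), it is dominated by
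$$2N^{-2}\,v^{(n_1)}\cdot D^{(n_2,1)}D^{(n_3,1)T}v^{(n_4)}$$
times the remaining $r-2$ normalized inner products. By (15) and (19), the error is $\mathcal O(1/N)$. Thus, inside a paired average, factors with different symbols may be treated as anticommuting.

*Step 2: the self-energy.* By (12),
$$\partial_tK(t,0)=\sum_Ig_Iu_I(t),\qquad u_I(t)=\frac\sigma N\sum_{j\in I}\{b_{Ij}(t),\gamma_j\}.$$
Duhamel's formula gives $\partial_Ib_{Ij}(t)=i\sigma\int_0^t[\gamma_I(s),b_{Ij}(t)]\,ds$.

Let $W_{j\mathbf l}$ be the antisymmetrized product of $\gamma_j,\gamma_{l_1},\dots,\gamma_{l_{q-1}}$. It equals their ordinary product when the indices are distinct, and vanishes otherwise. Using (1), we obtain the exact formula
$$\sum_I\partial_Iu_I(t)=-\frac1{4N^q}\sum_{j,\mathbf l}\int_0^t\Bigl\{\bigl[W_{j\mathbf l}(s),\ \gamma_{l_{q-1}}(t)\cdots\gamma_{l_1}(t)\bigr],\ \gamma_j\Bigr\}\,ds ,\tag{20}$$
where all indices range freely.

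Each Taylor coefficient of (20) is a fixed linear combination of paired averages, so Step 1 applies. After reordering, all terms in the antisymmetrization contribute equally. The average over $\mathbf l$ replaces the commutator by
$$\gamma_j(s)\bigl(G(s,t)^{q-1}+G(t,s)^{q-1}\bigr).$$
The average over $j$ of the anticommutator then gives $4\Sigma(t,s)K(s,0)$. Therefore, coefficient by coefficient,
$$\mathcal E(t)=\sum_I(g_I-\partial_I)u_I(t)+\mathcal O(1/N).\tag{21}$$

*Step 3: two bounds.* Let $U_I$ be a fixed Taylor coefficient of $u_I(t)$, and put $X=\sum_I(g_I-\partial_I)U_I$. These operators are Hermitian. We claim that
$$\sum_IU_I^2=\mathcal O(N^{-2}),\qquad\sum_I(\partial_IX)^2=\mathcal O(N^{-1}).\tag{22}$$

For the first bound, use $\{b,\gamma_j\}=2(P_jb)\gamma_j$ and the word expansion of Appendix A. They show that $U_I$ is dominated by $C\sigma/N$ times a sum of boundedly many terms
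$$D^{(n_1,1)}_{l_1,j}\,v^{(n_2)}_{l_2}\cdots v^{(n_{q-1})}_{l_{q-1}},$$
where $(j,l_1,\dots,l_{q-1})$ is an ordering of $I$. Since $\|D^{(n,1)}\|_2^2\le N\|D^{(n,1)}\|^2$, the sum over $I$ of the squared majorants is at most
$$C\sigma^2N^{-2}N^{q-1}Z^c\le CN^{-2}Z^c .$$
Now apply (19).

For the second bound, note that $X$ is a fixed linear combination of paired averages, by (20) and the definition of $K$. Hence $X\prec f$, where $f$ is a fixed polynomial in the quantities $N^{-1}v^{(n)}\cdot v^{(n')}$. By (15), $|f|\le CZ^c$ for all complex $g$.

Since $\zeta$ is a seminorm, Cauchy's estimate bounds the derivative of $f$ in a direction $h$ by
$$CZ^c\zeta(h)\le CZ^cN^{-1/2}\|h\|_2 .$$
Thus $\sum_I(\partial_IX)^2\prec\sum_I(\partial_If)^2\le CN^{-1}Z^{2c}$. This proves (22).

*Step 4: integration by parts.* Let $\operatorname{tr}$ be the normalized trace, and put
$$Y=\Bigl\|\sum_IU_I^2\Bigr\|^{1/2}\Bigl\|\sum_I(\partial_IX)^2\Bigr\|^{1/2}.$$
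For integers $a,b\ge0$ with $a+b=2N-2$, we have
$$\Bigl|\sum_I\operatorname{tr}\bigl(U_IX^a(\partial_IX)X^b\bigr)\Bigr|\le Y\operatorname{tr}X^{2N-2}.$$
To see this, use an eigenbasis of $X$, with eigenvalues $\lambda_x$. The symmetric matrix with entries $\sum_I|(U_I)_{xy}|\,|(\partial_IX)_{yx}|$ has row sums at most $Y$. Young's inequality applied to $|\lambda_y|^a|\lambda_x|^b$ then gives the claim.

Gaussian integration by parts yields
$$\mathbb E\operatorname{tr}X^{2N}=\sum_I\mathbb E\operatorname{tr}\bigl(U_I\,\partial_I(X^{2N-1})\bigr)\le2N\,\mathbb E\bigl[Y\operatorname{tr}X^{2N-2}\bigr].$$
By Hölder's inequality and (22),
$$\bigl(\mathbb E\operatorname{tr}X^{2N}\bigr)^{1/N}\le2N\|Y\|_{L^N}\le CN^{-1/2}.$$
Since $\|X\|^{2N}\le2^{N/2}\operatorname{tr}X^{2N}$, the $L^{2N}$ norm of $\|X\|$ is at most $CN^{-1/4}$.

By (21), the same bound holds for each Taylor coefficient of $\mathcal E$. Its norm therefore exceeds $2CN^{-1/4}$ with probability at most $4^{-N}$. The Borel–Cantelli lemma completes the proof. ∎
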